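\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ds}{\,d\sigma^N}

\title{Exact Entropic Relaxation in Kac's Model with Soft Potentials.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the large time asymptotics of the entropy in the three dimensional Kac model with soft long range interactions, uniformly in the number $N$ of particles. This covers the Boltzmann master equation without angular cutoff and the Landau master equation with Coulomb potential. To leading order the entropy per particle is $-\frac32\E\log\vartheta_t$, where $\vartheta_t$ is the fraction of the energy that an explicit fragmentation process, started from the initial velocities, has reduced to dust by time $t$. The initial density is only assumed to be symmetric and at most exponential in $N$; no moment bound, regularity or chaoticity is needed. It follows that such states relax uniformly in $N$ exactly when their energy is uniformly integrable, that every entropically chaotic family relaxes uniformly in $N$, and that heavy tails produce a power law whose exponent and constant we compute. The main tool is a many body Cercignani inequality with an asymptotically exact defect.
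\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

An elastic collision between particles with velocities $v=m+r\omega$ and $v_*=m-r\omega$, where $m\in\R^3$, $r\ge0$ and $\omega\in\mathbb S^2$, changes only $\omega$. The spatially homogeneous Boltzmann and Landau equations can therefore both be written as
\begin{equation}\label{eq:kinetic}
\partial_tf(v)=\int_{\R^3}|v-v_*|^{-a}\,\cB(f\otimes f)(v,v_*)\,dv_*,
\end{equation}
with an operator $\cB$ acting in $\omega$. This paper concerns \emph{soft potentials}, $0<a<4$, in one of the following two cases.
\begin{enumerate}
\item[(B)] $\cB U(\omega)=\int_{\mathbb S^2}(U(\omega')-U(\omega))\,b(\theta)\,d\omega'$, where $\cos\theta=\omega\cdot\omega'$, $\int\theta^2b\,d\omega'<\infty$, and $b(\theta)\ge b_0\theta^{-2-2\nu}$ for some $b_0>0$ and $0<\nu<1$.
\item[(L)] $\cB=4\Delta_{\mathbb S^2}$. In this case we set $\nu=1$.
\end{enumerate}
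Case (B) contains the Boltzmann equation for the potentials $|x|^{-s}$ with $1<s<4$. Case (L) is the Landau equation, and $a=3$ is the Coulomb interaction.

Kac \cite{Kac} proposed to study the approach to equilibrium in such equations through a linear model with many particles. Its state space is the sphere
\[
\cS_N=\Big\{V=(v_1,\dots,v_N)\in(\R^3)^N:\ \sum v_i=0,\ \sum|v_i|^2=3N\Big\},\qquad N\ge3,
\]
with uniform probability measure $\sigma^N$. A density with respect to $\sigma^N$ evolves by the master equation
\begin{equation}\label{eq:master}
\partial_tF_t=L_NF_t,\qquad L_N=\frac1N\sum_{i<j}|v_i-v_j|^{-a}\cB_{ij},
\end{equation}
where $\cB_{ij}$ acts on the pair $(v_i,v_j)$. The entropy and the entropy production are
\[
H_N(F)=\int F\log F\ds,\qquad D_N(F)=-\int\log F\,L_NF\ds,
\]
the latter understood as a Dirichlet form with values in $[0,\infty]$. The problem is to describe the decay of $H_N(F_t)/N$ uniformly in $N$.

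Most of what is known concerns collision rates that do not decrease with the relative speed. For constant rates the spectral gap is bounded below uniformly in $N$ \cite{Jan,CCL,CGL}, but this does not control $H_N/N$ on a time scale independent of $N$. The inequality $D_N\ge cH_N$, known as the many body Cercignani conjecture, would do so. It is false \cite{CCRLV,Einav1,Einav2}: in Kac's one dimensional model, Villani's lower bound of order $1/N$ \cite{V03} has the right order \cite{GWX}. In the counterexamples a vanishing fraction of the particles carries a positive fraction of the energy.

Carrapatoso and Einav \cite{CE} observed that the states of \cite{Einav1} have unbounded fourth moment and are not entropically chaotic. They asked what happens when these two features are excluded, and they constructed entropically chaotic states without a fourth moment. We recall the definitions. We write $\Pi_jF$ for the $j$-particle marginal of $F\sigma^N$, and $\gamma$ for the standard Gaussian on $\R^3$.

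\begin{definition}
A family $\{F^N\}$ of symmetric probability densities on $\cS_N$ is \emph{$f$-chaotic} if $\Pi_jF^N\rightharpoonup f^{\otimes j}$ for every $j$. It is \emph{entropically $f$-chaotic} if, in addition, each $H_N(F^N)$ is finite and $H_N(F^N)/N\to H(f|\gamma)=\int f\log(f/\gamma)<\infty$.
\end{definition}

Mischler and Mouhot \cite{MM} proved relaxation uniformly in $N$ for Maxwell molecules and hard spheres, for suitable chaotic data, by transferring it from the limit equation. Carlen, Carvalho and Einav \cite{CCE} found entropy production inequalities independent of $N$, under a condition that is not known to propagate. For soft potentials, propagation of chaos has been the subject of much recent work; see \cite{FM,FW} and the references there. In particular Feng and Wang \cite{FW} prove it uniformly in time and in relative entropy in the Coulomb case, for tensorised data with Gaussian decay and bounds on two logarithmic derivatives. They too use the relaxation of the limit equation. For \eqref{eq:kinetic} itself, Carlen, Carvalho and Lu \cite{CCLu} bounded the distance to equilibrium from below by the initial energy tail. In the Coulomb case Carrapatoso, Desvillettes and He \cite{CDH} proved an algebraic upper bound for data with more than $19/2$ moments.

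We work directly with \eqref{eq:master}, and obtain an asymptotic formula for the entropy. It rests on the familiar physical picture of a collision cascade. A particle of large speed $r$ sees most of the others at rest. In case (B) it therefore splits, at rate $r^{-a}b(\theta)\,d\omega'$, into two particles with speeds $r\cos\frac\theta2$ and $r\sin\frac\theta2$, and these split in turn. The energies form a self-similar fragmentation of index $-a/2$ \cite{Ber}. As the index is negative, the energy is reduced to dust in finite time \cite{Haas}. Let $M(t)$ be the sum of the squared speeds of the fragments at time $t$, starting from one particle of speed $1$. In case (L) the cascade degenerates to the friction law $\dot r=-2r^{1-a}$, and we set
\[
M(t)=(1-2at)_+^{2/a}.
\]
In both cases $\E M(t)=\mathbb P(\zeta>t)$ for a positive random variable $\zeta$, described in Section \ref{sec:prelim}. With independent copies $M_i$ of $M$, put
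\[
\cE_t(V)=\frac1N\sum_{i=1}^N|v_i|^2M_i\big(t|v_i|^{-a}\big),\qquad
\vartheta_t(V)=\max\Big(1-\frac{\cE_t(V)}3,\frac1N\Big).
\]
In the gas, the dust corresponds to the thermalised particles and $\vartheta_t$ to their temperature. The floor $1/N$ only serves to keep the logarithm below bounded. Given $F_0$ and $q>0$, and writing $\jp v=(1+|v|^2)^{1/2}$, define
\[
\cH_N(t)=-\frac32\int\E\log\vartheta_t\;F_0\ds,\qquad
\Theta_q(t)=\int\jp v^2\min\Big(1,\frac{\jp v^a}t\Big)^q\,d\Pi_1F_0 .
\]
Note that $t^{-q}\le\Theta_q(t)\le4$ for $t\ge1$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $A,q,\varepsilon>0$. There is $t_0=t_0(a,\cB,A,q,\varepsilon)$ such that, for every $N\ge3$ and every symmetric probability density $F_0\le e^{AN}$,
\begin{equation}\label{eq:main}
\Big|\frac{H_N(F_t)}N-\cH_N(t)\Big|\le\varepsilon\,\Theta_q(t)\qquad\text{for all }t\ge t_0 .
\end{equation}
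Moreover, $H_N(F_t)/N\le C\,\Theta_q(t)$ for all $t\ge1$, with $C=C(a,\cB,A,q)$.
\end{theorem}

In the Coulomb case, and up to the floor, the main term is
\[
-\frac32\int\log\Big(1-\frac1{3N}\sum_{i=1}^N\big(|v_i|^3-6t\big)_+^{2/3}\Big)F_0\ds .
\]
The error in \eqref{eq:main} is at most $4\varepsilon$. The theorem thus gives the whole relaxation profile of states in which a few particles carry a fixed part of the energy. The error is also small compared with the main term when the energy tail of $\Pi_1F_0$ behaves like a power up to speeds of order $t^{1/a}$, and $q$ is large.

A first consequence identifies the obstruction to uniform relaxation.

\begin{theorem}\label{thm:criterion}
Let $F_0^N\le e^{AN}$ be symmetric probability densities. Then
\begin{equation}\label{eq:uniform}
\lim_{t\to\infty}\ \sup_N\frac{H_N(F^N_t)}N=0
\end{equation}
if and only if $\lim_{R\to\infty}\sup_N\int_{|v|>R}|v|^2\,d\Pi_1F_0^N=0$. If the measures $\Pi_1F_0^N$ have bounded moments of order $2+p$, with $p>0$, the supremum in \eqref{eq:uniform} is $O(t^{-p/a})$.
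\end{theorem}

For entropically chaotic families no pointwise bound is needed.

\begin{theorem}\label{thm:chaotic}
Every entropically $f$-chaotic family $\{F_0^N\}$ satisfies \eqref{eq:uniform}. If $\int_{|v|>R}|v|^2f\sim KR^{-p}$ as $R\to\infty$, with $K,p>0$, then
\[
\lim_{t\to\infty}\ \limsup_{N\to\infty}\Big|t^{p/a}\,\frac{H_N(F^N_t)}N-\frac K2\,\E\zeta^{p/a}\Big|=0 .
\]
In the Coulomb case $\E\zeta^{p/3}=6^{-p/3}\,\Gamma(1+\frac p3)\Gamma(\frac53)/\Gamma(\frac{5+p}3)$.
\end{theorem}

The tails considered in \cite{CE} correspond to $0<p<2$. All these results rest on a corrected form of the many body Cercignani conjecture. Let
\[
e_R(V)=\frac1N\sum_{|v_i|>R}|v_i|^2,\qquad h_0(e)=-\frac32\log\Big(1-\frac e3\Big).
\]

\begin{theorem}\label{thm:cercignani}
Let $A,p>0$ and $0<\varepsilon<1$. There are $C$ and $n_0$ such that, for all $N,R\ge n_0$ and all symmetric probability densities $F\le e^{AN}$,
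\begin{align}
\frac{H_N(F)}N&\le(1+\varepsilon)\int h_0(e_R)F\ds+C\Big(R^{4+2a}\frac{D_N(F)}N+R^{-p}+e^{-N}\Big),\label{eq:upper}\\
\frac{H_N(F)}N&\ge(1-\varepsilon)\int h_0(e_R)F\ds-R^{-p}.\label{eq:lower}
\end{align}
\end{theorem}

Several ingredients of the proofs come from earlier work. Integrating along a heat flow that commutes with the collisions is the method of Toscani and Villani \cite{TV}, which Villani applied on Kac's sphere in \cite{V03}. Lemma \ref{lem:rigid} is a discrete, localised version of the cross product argument of Desvillettes and Villani \cite{DV,Des}. Controlling the singularity at $v=v_*$ by the entropy production goes back to \cite{V98}. To these we add a treatment of the fast particles by Hamilton's Harnack inequality, an entropy weighted by the energy tail, and a duality with the fragmentation process.

Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:cercignani} proves Theorem \ref{thm:cercignani}. Section \ref{sec:fast} compares the fast particles with the fragmentation process, and Section \ref{sec:relax} proves Theorems \ref{thm:main}--\ref{thm:chaotic}. Section \ref{sec:final} contains some closing comments. Two auxiliary lemmas are proved in the Appendix.

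\section{Preliminaries.}\label{sec:prelim}

Fix $A,q>0$ and an even integer $k\ge24(q+1)$. A symmetric probability density $F\le e^{AN}$ is called \emph{admissible}. Positive constants $c,C$ depend only on $a,\cB,A,q,k$; any further dependence is shown by a subscript.

\subsection*{The Master Equation.}
Let $\sT_\tau=e^{\tau\Delta_{\mathbb S^2}}$, and let $p_\tau(\theta)$ be its kernel. For $n\ge1$ let $\cB^{(n)}$ be the jump operator with kernel $b_n=\min(b,n)$ in case (B), and $b_n=np_{4/n}$ in case (L). Then
\begin{equation}\label{eq:bn}
\int\theta^2b_n\,d\omega'\le C,\qquad\int_{\theta\le1/2}\theta^2b_n\,d\omega'\ge c,
\end{equation}
and $\cB^{(n)}\to\cB$ in norm as operators from $C^3(\mathbb S^2)$ to $L^\infty(\mathbb S^2)$. Put
\[
L_N^{(n)}=\frac1N\sum_{i<j}\min\big(n,|v_i-v_j|^{-a}\big)\cB^{(n)}_{ij}.
\]
These are bounded symmetric Markov generators. Their Dirichlet forms increase to the form of $L_N$, which is finite on smooth functions. By the monotone convergence theorem for closed forms \cite{Simon}, the semigroups converge strongly in $L^2(\sigma^N)$. By the solution of \eqref{eq:master} we mean the one given by the limiting semigroup. It remains admissible if $F_0$ is.

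Write $z=v_1-v_2$, and let $\sT_\tau$ act on the pair $(v_1,v_2)$. We use the entropy production only through
\[
\cD(F)=\sup_{0<\tau\le1}\tau^{-\nu}\int\jp z^{-a}\,\Gamma_\tau(F)\ds,\qquad
\Gamma_\tau(F)=\sT_\tau(F\log F)-\sT_\tau F\log\sT_\tau F\ge0 .
\]
For $G\ge0$ on $\mathbb S^2$ we have
\begin{equation}\label{eq:debruijn}
\int\Gamma_\tau(G)\,d\omega=\int_0^\tau i(\sT_uG)\,du,\qquad i(G)=\int\frac{|\nabla_\omega G|^2}G\,d\omega,
\end{equation}
and $i(\sT_uG)$ is nonincreasing in $u$.

\begin{lemma}\label{lem:basic}
For admissible $F$ we have $D_N(F)\ge cN\cD(F)$. For admissible $F_0$ and $0\le s\le t$,
\begin{gather}
H_N(F_t)+cN\int_s^t\cD(F_u)\,du\le H_N(F_s),\label{eq:Htheorem}\\
H_N(F_t)\le\exp\big(AN-ct/N^2\big).\label{eq:gap}
\end{gather}
\end{lemma}

\begin{proof}
By the convexity of $x\log x$,
\[
\int\Gamma_\tau(G)\,d\omega\le\int(G-\sT_\tau G)\log G\,d\omega=\frac12\iint p_\tau\,(G-G')\log\frac G{G'}\,d\omega\,d\omega' .
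\]
For $\tau\le1$ and $n\ge n(\tau)$ it follows that
\[
\int\Gamma_\tau(G)\,d\omega\le-C\tau^\nu\int\log G\,\cB^{(n)}G\,d\omega .
\]
In case (B) this holds because $p_\tau\le C\tau^{-1}e^{-c\theta^2/\tau}\le C\tau^\nu b_n$. In case (L), apply the previous bound at time $4/n$, and use the concavity of \eqref{eq:debruijn} in $\tau$. The same inequality holds with $\cB$ in place of $\cB^{(n)}$, and gives the first claim by symmetry.

The entropy inequality for $L_N^{(n)}$ now yields \eqref{eq:Htheorem} for the approximate solutions, with $s=0$, with the supremum in $\cD$ restricted to a finite set, and with $n$ large. Let $n\to\infty$, let the finite set increase to a dense one, and use the semigroup property.

By \cite{CGL}, $\operatorname{Var}(F)\le\frac CN\sum_{i<j}\int\operatorname{Var}_{ij}(F)\ds$, where $\operatorname{Var}_{ij}$ is the variance in the variable $\omega$ of the pair $(v_i,v_j)$. Since $|v_i-v_j|^2\le6N$ and $b_1\ge c$, the spectral gap of $L_N$ is at least $c/N^2$. Finally $H_N(F_t)\le\operatorname{Var}(F_t)$ and $\operatorname{Var}(F_0)\le e^{AN}$.
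\end{proof}

\subsection*{Weights.}
Fix a smooth nondecreasing function $\chi$ with $\chi(x)=x^k$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. Let $\kappa=\min(1,4-a)$. For $\rho\ge1$ put
\[
\psi_\rho(v)=|v|^2\chi(|v|/\rho)+\rho^{-k},\qquad
\tilde\psi_\rho(v)=\jp v^{-a}\min(\jp v,\rho)^{-\kappa}\,\psi_\rho(v).
\]
The function $\psi_\rho$ decreases with $\rho$ and is comparable to $\jp v^2\min(1,\jp v/\rho)^k$. We write
\[
X_\rho(V)=\frac1N\sum_i\psi_\rho(v_i),\qquad\tilde X_\rho(V)=\frac1N\sum_i\tilde\psi_\rho(v_i).
\]
Thus $e_\rho\le X_\rho\le4$.

\subsection*{Spread Configurations.}
A configuration is \emph{$\lambda$-spread} if no line of $\R^3$ has more than $N/2$ of the $v_i$ within distance $\lambda$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:spread}
There is $\lambda=\lambda(A)\in(0,1)$ such that, for $N\ge8$, the configurations that are not $2\lambda$-spread have $\sigma^N$-measure at most $e^{-(A+2)N}$.
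\end{lemma}

We fix this $\lambda$, and write ``spread'' for ``$\lambda$-spread''. At most $3N/16$ particles have speed above $4$. Hence, for a spread configuration and any line $\ell$,
\begin{equation}\label{eq:quarter}
\#\{i:\ |v_i|\le4,\ \operatorname{dist}(v_i,\ell)>\lambda\}\ge N/4 .
\end{equation}
In particular $e_r\le3-\lambda^2/4$ for $r\ge4$. Let $h$ equal $h_0$ on $[0,3-\lambda^2/32]$, continued up to $4$ by its second order Taylor polynomial. Then $h$ is convex, increasing and of class $C^2$, and $h\le h_0$ on $[0,3)$.

\subsection*{The Fragmentation Process.}
In case (B) the process has the following recursive description \cite{Ber,Ber2}. Let $(u,\theta_u)$ be a Poisson process of intensity $du\,b\,d\omega'$, and put
\[
x_u=\prod_{u'\le u}\cos\frac{\theta_{u'}}2,\qquad\alpha_u=\int_0^ux_{u'}^a\,du' .
\]
A particle of initial speed $r$ has speed $rx_u$ at time $r^a\alpha_u$. At each jump it emits a particle of speed $rx_{u-}\sin\frac{\theta_u}2$, which evolves independently by the same rule. The sum of the squared speeds is distributed as $r^2M(tr^{-a})$, and $M$ is nonincreasing. By the tagged fragment formula \cite{Ber,Haas},
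\[
S(t):=\E M(t)=\mathbb P(\zeta>t),\qquad\zeta=\int_0^\infty e^{-a\xi_u}\,du,
\]
where $\xi$ is the subordinator with Laplace exponent
\[
\Phi(p)=\int\Big(1-\cos^{2+p}\frac\theta2-\sin^{2+p}\frac\theta2\Big)b\,d\omega' .
\]
One has $\E\zeta^j=j!/(\Phi(a)\cdots\Phi(ja))$ for $j\in\mathbb N$ \cite{BY}, and $\zeta$ has no atoms \cite{BLM}. So, in both cases (B) and (L),
\begin{equation}\label{eq:S}
S\text{ is continuous},\qquad S(0)=1,\qquad S(t)\le C_jt^{-j}\ \text{ for all }j .
\end{equation}

Averaging in time will give us smooth test functions. Let $T\ge1$ and $0<\delta<1$. Let $g$ be smooth and nondecreasing, with $g=0$ on $(-\infty,\delta]$ and $g=1$ on $[2\delta,\infty)$. For $s\ge0$ put
\begin{equation}\label{eq:Y}
\cY_s(V)=\int g'(x)\,\cE_{s+xT}(V)\,dx,\qquad\text{so that}\qquad\cE_{s+2\delta T}\le\cY_s\le\cE_{s+\delta T}.
\end{equation}

\begin{lemma}\label{lem:dual}
Let $l>0$ and $\rho=T^{1/a}$. There are radial functions $0\le\varphi_s\le N$ with
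\[
\E e^{-l\cY_s(V)}=\prod_i\Big(1-\frac{\varphi_s(v_i)}N\Big)
\]
such that, for $0\le s\le T$ and $0<|v|^2\le3N$,
\begin{gather}
|D^j\varphi_s(v)|\le C_{\delta,l}\,|v|^{2-j}\min(1,|v|/\rho)^k,\qquad0\le j\le3,\label{eq:phibounds}\\
\partial_s\varphi_s(v)=|v|^{-a}\,\cB P_s(v,0),\label{eq:backward}
\end{gather}
where $P_s(v,v_*)=\varphi_s(v)+\varphi_s(v_*)-\varphi_s(v)\varphi_s(v_*)/N$.
\end{lemma}

\begin{proof}
Let $\mu=-dM$, a random probability measure on $(0,\infty)$. By Fubini's theorem the contribution to $N\cY_s$ of a particle of speed $r$ has the law of
\[
y(s,r)=r^2\int g\Big(\frac{r^au-s}T\Big)\mu(du).
\]
Put $U(s,r)=\E e^{-ly(s,r)/N}$ and $\varphi_s(v)=N(1-U(s,|v|))$. The integrand in $y$ vanishes when $r^au<\delta T$, and is constant when $r^au>3T$. Hence
\[
|(r\partial_r)^jy|\le C_\delta\,r^2M(\delta Tr^{-a}),\qquad0\le j\le3 .
\]
Since $r^2\le3N$, this gives $|(r\partial_r)^j\varphi_s|\le C_{\delta,l}\,r^2S(\delta Tr^{-a})$, and \eqref{eq:phibounds} follows from \eqref{eq:S}.

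In case (B) the recursive description gives, for $r^aw<\delta T$,
\[
U(s,r)=\E\Big[U(s-r^a\alpha_w,\,rx_w)\prod_{u\le w}U\big(s-r^a\alpha_u,\,rx_{u-}\sin\tfrac{\theta_u}2\big)\Big].
\]
The function $U$ is $C^1$ and $1-U(s,r)=O(r^2)$. So the bracket is a process of finite variation in $w$, with jumps $O(\theta_u^2)$. Using the compensation formula and differentiating at $w=0$, we get
\[
r^a\partial_sU(s,r)=\int\big[U(s,r\cos\tfrac\theta2)\,U(s,r\sin\tfrac\theta2)-U(s,r)\big]b\,d\omega' .
\]
This is \eqref{eq:backward}. In case (L), $U$ is a function of $r^a-2as$, and equals $1$ for small $r$. Hence $r^a\partial_sU=-2r\partial_rU$. This is also the value at $\theta=0$ of $4\Delta_{\mathbb S^2}[U(s,r\cos\frac\theta2)U(s,r\sin\frac\theta2)]$.
\end{proof}

\section{A Many Body Cercignani Inequality with a Defect.}\label{sec:cercignani}

In this section $F$ is admissible and $N\ge8$. We write $\nabla$ and $\Delta$ for the gradient and Laplacian of $\cS_N$, a round sphere of dimension $3N-4$ and radius $\sqrt{3N}$. Put
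\[
F^s=e^{s\Delta}F,\qquad\xi=(\xi_1,\dots,\xi_N)=\nabla\log F^s .
\]
For $s>0$ the density $F^s$ is smooth, positive and admissible. The Ricci curvature is $(3N-5)/3N\ge\frac12$. The Bakry--\'Emery theorem \cite{BGL} therefore gives $H_N(F^\tau)\le e^{-\tau}H_N(F)$, and so
\begin{equation}\label{eq:BE}
(1-e^{-\tau})H_N(F)\le\int_0^\tau\!\!\int|\xi|^2F^s\ds\,ds .
\end{equation}
For a function $u$ of $v_1$ alone,
\begin{equation}\label{eq:laplace}
\Delta u=\Big(1-\frac1N\Big)\operatorname{tr}D^2u-\frac{D^2u(v_1,v_1)+(3N-4)\,v_1\cdot Du}{3N}.
\end{equation}
The same formula holds for a function of $z$, with $z$ in place of $v_1$ and $2$ in place of $1-1/N$.

We first bound the part of $\xi$ that is tangent to a collision sphere. Let
\[
J(F)=\int\jp z^{-a-2}\,\frac{|\nabla_\omega F|^2}F\ds,\qquad\omega=z/|z| .
\]

\begin{lemma}\label{lem:angular}
For all $\tau>0$, $\ \int_0^\tau J(F^s)\,ds\le Ce^{C\tau}\min(1,\tau)^\nu\,\cD(F)$.
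\end{lemma}

\begin{proof}
Let $u=\min(1,\tau)$. The group $SO(3)$ acts isometrically on $\cS_N$ by rotating $z$ while fixing $v_1+v_2,v_3,\dots,v_N$. The operator $\sT_u$ is an average of these isometries, so it commutes with $\Delta$. Hence
\[
(\Delta-\partial_s)\Gamma_u(F^s)=\sT_u\frac{|\nabla F^s|^2}{F^s}-\frac{|\nabla\sT_uF^s|^2}{\sT_uF^s}.
\]
Split each gradient into its components tangent and normal to the orbits. The splitting is invariant under the group. By the Cauchy--Schwarz inequality, each component makes a nonnegative contribution to the right hand side. The tangent component of $\nabla F^s$ has squared length $2|z|^{-2}|\nabla_\omega F^s|^2$. Therefore
\[
(\Delta-\partial_s)\Gamma_u(F^s)\ge\jp z^{-2}\Big(\sT_u\frac{|\nabla_\omega F^s|^2}{F^s}-\frac{|\nabla_\omega\sT_uF^s|^2}{\sT_uF^s}\Big).
\]
Let $y(s)=\int\jp z^{-a}\Gamma_u(F^s)\ds$. By \eqref{eq:laplace} we have $\Delta\jp z^{-a}\le C\jp z^{-a}$. By \eqref{eq:debruijn} we have $J(\sT_uF^s)\le y(s)/u$. Thus
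\[
y'\le(C+1/u)\,y-J(F^s).
\]
Since $y\ge0$ and $y(0+)\le u^\nu\cD(F)$, Gr\"onwall's lemma gives the claim.
\end{proof}

For the fast particles we do not use the collisions at all.

\begin{lemma}\label{lem:fastscore}
For $s>0$ and $r\ge1$,
\[
\int_{|v_1|>r}|\xi_1-v_1|^2F^s\ds\le C\Big(1+\frac1s\Big)r^{-2}\int X_rF^s\ds .
\]
\end{lemma}

\begin{proof}
Hamilton's theorem \cite{Ham} applies to positive solutions of the heat equation on a compact manifold with parallel Ricci tensor and nonnegative sectional curvature. It states that $\operatorname{Hess}\log F^s\ge-\frac1{2s}\operatorname{Id}$.

Let $x$ be one coordinate of $v_1$, and let $Z=\nabla x$. Then
\[
|Z|^2+\frac{x^2}{3N}=1-\frac1N,\qquad\operatorname{div}Z=-\frac{3N-4}{3N}\,x,\qquad\nabla_ZZ=-\frac x{3N}Z .
\]
Put $\eta=Z\log F^s-(1-\frac1N)x$. Integration by parts gives, for smooth $u$,
\[
\int u\,\eta\,F^s\ds=-\int\Big(Zu+\frac{xu}{3N}\Big)F^s\ds .
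\]
Also,
\[
Z\eta+\frac{x\eta}{3N}=\operatorname{Hess}\log F^s(Z,Z)-\Big(1-\frac1N\Big)^2\ge-\frac1{2s}-1 .
\]
Take $u=w^2\eta$ with $w=\chi(|v_1|/r)$. Since $2|w\eta\,Zw|\le\frac12w^2\eta^2+2|Dw|^2$, we obtain
\[
\int w^2\eta^2F^s\ds\le\int\Big(4|Dw|^2+\Big(2+\frac1s\Big)w^2\Big)F^s\ds .
\]
Now $w^2+|Dw|^2\le Cr^{-2}\psi_r(v_1)$. The corresponding coordinate of $\xi_1-v_1$ is $\eta-x/N$, and $|x|/N\le1$. Summing over the three coordinates finishes the proof.
\end{proof}

The next lemma shows that these two bounds together control a tangent vector.

\begin{lemma}\label{lem:rigid}
Let $V$ be spread, $r\ge4$ and $I=\{i:|v_i|\le r\}$. If $\sum\eta_i=0$ and $\sum\eta_i\cdot v_i=0$, then
\[
\sum_i|\eta_i|^2\le\frac CN\sum_{i,j\in I}|(v_i-v_j)\times(\eta_i-\eta_j)|^2+C\sum_{i\notin I}|\eta_i|^2 .
\]
\end{lemma}

\begin{proof}
Choose $\alpha\in\R^3$ and $\beta\in\R$ so that $p_i=\alpha+\beta v_i$ minimises $\sum_I|\eta_i-p_i|^2$. Put $y_i=\eta_i-p_i$ and $x_i=v_i-|I|^{-1}\sum_Iv_j$. The sums over $I$ of $x_i$, of $y_i$ and of $x_i\cdot y_i$ vanish. We have
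\[
(v_i-v_j)\times(\eta_i-\eta_j)=(x_i\times y_i+x_j\times y_j)-(x_i\times y_j+x_j\times y_i),
\]
and the two brackets are orthogonal in $\ell^2(I\times I)$. The double sum in the statement is therefore at least
\[
\sum_{i,j\in I}|x_i\times y_j+x_j\times y_i|^2=2\sum_{i,j\in I}|x_i\times y_j|^2+2\Big|\sum_Ix_i\otimes y_i\Big|^2\ge\frac{\lambda^2N}2\sum_I|y_j|^2,
\]
where the last step uses \eqref{eq:quarter}.

It remains to bound $p$. By \eqref{eq:quarter}, at least $N/4$ indices in $I$ satisfy $|p_i|\ge\lambda|\beta|$ and $|\alpha|\le|p_i|+4|\beta|$. Hence
\[
\sum_{i=1}^N|p_i|^2=N(|\alpha|^2+3\beta^2)\le C\sum_I|p_i|^2 .
\]
On the other hand $\sum_I|p_i|^2=\sum_I\eta_i\cdot p_i=-\sum_{I^c}\eta_i\cdot p_i$. The Cauchy--Schwarz inequality gives $\sum_I|p_i|^2\le C\sum_{I^c}|\eta_i|^2$.
\end{proof}

\begin{proposition}\label{prop:defect}
For $0<\varepsilon<1$ there is $n_\varepsilon$ such that, for $N,R\ge n_\varepsilon$ and admissible $F$,
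\[
\frac{H_N(F)}N\le\int\big(h(X_R)+\varepsilon X_R\big)F\ds+C_\varepsilon\big(R^{2+a}\cD(F)+R^{-k/2}+e^{-N}\big).
\]
\end{proposition}

\begin{proof}
We may assume $\varepsilon<\frac12$, and it suffices to obtain $C\varepsilon X_R$ in place of $\varepsilon X_R$. We estimate the right hand side of \eqref{eq:BE} with $\tau=\log(1/\varepsilon)$.

\emph{Step 1: configurations that are not spread.} Call this set $\Omega$, and let $u=(1-\operatorname{dist}(V,\Omega)/\lambda)_+$, with the Euclidean distance. Where $u>0$ the configuration is not $2\lambda$-spread. We have
\[
\frac d{ds}\int u^2F^s\log F^s\ds\le-\frac12\int u^2|\xi|^2F^s\ds+2\int|\nabla u|^2F^s(1+\log F^s)^2\ds .
\]
Lemma \ref{lem:spread} and the bound $F^s\le e^{AN}$ then give
\begin{equation}\label{eq:bad}
\int_0^\tau\!\!\int_\Omega|\xi|^2F^s\ds\,ds\le C_\varepsilon e^{-N}.
\end{equation}

\emph{Step 2: spread configurations.} Let $r\ge R\ge4$, $e=e_r(V)$ and $m=\frac1N\sum_{|v_i|>r}v_i$. Note that $|m|\le1$ and $3-e\ge\lambda^2/4$. Define
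\[
\xi_i^0=\frac3{3-e}\Big(v_i\mathbf 1_{|v_i|>r}-\frac e3\,v_i-m\Big).
\]
This vector is tangent to $\cS_N$, and
\[
\frac{|\xi^0|^2}N=\frac9{(3-e)^2}\Big(e-\frac{e^2}3-|m|^2\Big)\le\frac{3e}{3-e}=2e\,h'(e)\le2X_Rh'(X_R).
\]
If $|v_i|,|v_j|\le r$, then $\xi^0_i-\xi^0_j$ is parallel to $v_i-v_j$. If $|v_i|>r$, then $|\xi_i^0-v_i|\le C$, and there are at most $Nr^{-2}X_R$ such indices.

Apply Lemma \ref{lem:rigid} to $\xi-\xi^0$. Using symmetry, Lemma \ref{lem:fastscore} and the identity $|z\times(\xi_1-\xi_2)|=2|\nabla_\omega\log F^s|$, we obtain
\begin{equation}\label{eq:good}
\begin{split}
\frac1N\int_{\Omega^c}|\xi|^2F^s\ds\le{}&(1+\varepsilon)\int2X_Rh'(X_R)F^s\ds\\
&+C_\varepsilon\Big(r^{2+a}J(F^s)+\Big(1+\frac1s\Big)r^{-2}\int X_RF^s\ds\Big).
\end{split}
\end{equation}
We choose $r=r(s)=R\max(1,s^{-\nu/8})$. Since $(2+a)/8<1$, Lemma \ref{lem:angular} applied on dyadic intervals gives the first of the bounds
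\begin{equation}\label{eq:sints}
\int_0^\tau r^{2+a}J(F^s)\,ds\le C_\varepsilon R^{2+a}\cD(F),\qquad\int_0^\tau\Big(1+\frac1s\Big)r^{-2}\,ds\le C_\varepsilon R^{-2}.
\end{equation}
The second is immediate.

\emph{Step 3: the main term.} We have $v\cdot D\psi_R\ge2(\psi_R-R^{-k})$ and
\[
|v|\,|D\psi_R|+|v|^2|D^2\psi_R|+|D\psi_R|^2\le C\psi_R .
\]
Distinguishing the cases $|v|^2\ge R$ and $|v|^2<R$ also gives $|D^2\psi_R|\le C(R^{-1}\psi_R+R^{-k/2})$. By \eqref{eq:laplace},
\[
\Delta X_R\le-2X_R+C(N^{-1}+R^{-1})X_R+CR^{-k/2},\qquad|\nabla X_R|^2\le CX_R/N .
\]
Put $W=\int X_RF\ds$. For large $N$ and $R$ it follows that $\int X_RF^s\ds\le W+CR^{-k/2}$ for all $s$. Now integrate $\Delta h(X_R)=h'(X_R)\Delta X_R+h''(X_R)|\nabla X_R|^2$ against $F^s$ and over $0<s<\tau$. This gives
\[
\int_0^\tau\!\!\int2X_Rh'(X_R)F^s\ds\,ds\le\int h(X_R)F\ds+C_\varepsilon\big((N^{-1}+R^{-1})W+R^{-k/2}\big).
\]
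Insert this bound and \eqref{eq:bad}--\eqref{eq:sints} in \eqref{eq:BE}. Since $h(X_R)\le CX_R$, the result follows for $n_\varepsilon$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cercignani}]
For \eqref{eq:upper}, take $k\ge p+2$ and apply Proposition \ref{prop:defect} with $R^2$ and $\varepsilon/2$. Then use $X_{R^2}\le e_R+2R^{2-k}$, $h\le h_0$, $e\le2h_0(e)$ and Lemma \ref{lem:basic}.

For \eqref{eq:lower}, let $R^2\ge36/\varepsilon$. Suppose that $I=\{i:|v_i|>R\}$ has $j\ge1$ elements; necessarily $j\le3N/R^2$. On the space $\{\sum v_i=0\}$, the quadratic form $\sum_I|v_i|^2$ has rank at most $3j$ and is bounded by $|V|^2$. It is therefore bounded by the squared norm of an orthogonal projection of rank $3j$. Thus
\[
\frac{jR^2}{3N}\le\frac{e_R}3\le B_I,
\]
where under $\sigma^N$ the variable $B_I$ has the Beta law with parameters $\alpha=3j/2$ and $\beta=(3N-3-3j)/2$. With $u=(1-\frac\varepsilon2)\frac{3N}2$, we get
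\[
e^{(1-\varepsilon)Nh_0(e_R)}\le(1-B_I)^{-u}\,e^{-\varepsilon jR^2/4}.
\]
We have $\beta-u\ge\varepsilon N/2$. Since $x^\alpha\le\Gamma(x+\alpha)/\Gamma(x)\le(x+\alpha)^\alpha$ for $\alpha\ge1$,
\[
\int(1-B_I)^{-u}\ds=\frac{\Gamma(\alpha+\beta)\,\Gamma(\beta-u)}{\Gamma(\beta)\,\Gamma(\alpha+\beta-u)}\le(3/\varepsilon)^{3j/2}.
\]
Summing over $I$ gives
\[
\int e^{(1-\varepsilon)Nh_0(e_R)}\ds\le\big(1+(3/\varepsilon)^{3/2}e^{-\varepsilon R^2/4}\big)^N .
\]
We conclude with the inequality $H_N(F)\ge\int\phi F\ds-\log\int e^\phi\ds$.
\end{proof}

\section{The Fast Particles.}\label{sec:fast}

In this section we compute with the bounded generators $L_N^{(n)}$, and $F_t$ denotes the corresponding solution with admissible initial datum. The constants depend on $b_n$ only through \eqref{eq:bn}. The resulting bounds on integrals of bounded functions against $F_t$ pass to the limit $n\to\infty$.

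Say that $P$ is \emph{of class $(\rho,L)$} if it is a $C^3$ function of $y=(v,v_*)$ on the ball $|y|^2\le3N$, is symmetric in $v$ and $v_*$, and satisfies
\[
|D^2P(y)|\le L\min(1,|y|/\rho)^k,\qquad|D^3P(y)|\le L\,\frac{\min(1,|y|/\rho)^k}{\min(|y|,\rho)} .
\]
Both bounds are nondecreasing in $|y|$. The function $\psi_\rho(v)+\psi_\rho(v_*)$ is of class $(\rho,C)$. By \eqref{eq:phibounds}, the function $P_s$ of Lemma \ref{lem:dual} is of class $(\rho,C_{\delta,l})$. We write $KP=|v-v_*|^{-a}\cB^{(n)}P$, with $KP(0,0)=0$. The following lemma lets us replace a collision partner by a particle at rest.

\begin{lemma}\label{lem:pair}
Let $P$ be of class $(\rho,L)$, with $\rho\ge1$. Then
\begin{gather}
|KP(v,0)|\le CL\jp v^\kappa\,\tilde\psi_\rho(v),\label{eq:pair1}\\
\big|KP(v,v_*)\mathbf 1_{|v-v_*|\ge1}-KP(v,0)-KP(v_*,0)\big|\le CL\big(\jp{v_*}^2\tilde\psi_\rho(v)+\jp v^2\tilde\psi_\rho(v_*)\big).\label{eq:pair2}
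\end{gather}
If $|v-v_*|<1$ and $(v',v_*')$ results from a collision of angle $\theta$, then
\begin{equation}\label{eq:pair3}
|P(v',v'_*)-P(v,v_*)|^2\le CL^2\theta^2|v-v_*|^4\,\psi_\rho(v)\,\tilde\psi_\rho(v_*).
\end{equation}
\end{lemma}

\begin{proof}
Take $L=1$. An even function $u$ on the unit ball of $\R^3$ satisfies $|Du|\le\sup|D^2u|$. Taylor's formula and \eqref{eq:bn} then give $|\cB^{(n)}u|\le C\sup|D^2u|$, because the first order term vanishes on integration over the azimuth.

Apply this to $u(x)=P(m+rx,m-rx)$, where $m=(v+v_*)/2$ and $r=|v-v_*|/2$. With $w=\min(1,|(v,v_*)|/\rho)^k$, we find
\begin{equation}\label{eq:crude}
|\cB^{(n)}P|+|\nabla_\omega P|\le C|v-v_*|^2\,w .
\end{equation}
This implies \eqref{eq:pair1}. If $|v-v_*|<1$, then $w^2\le C\psi_\rho(v)\jp{v_*}^{-4}\psi_\rho(v_*)$. Since $a+\kappa\le4$, we get \eqref{eq:pair3}.

For \eqref{eq:pair2} assume $|v_*|\le|v|$. The term $KP(v_*,0)$ is bounded by the right hand side, by \eqref{eq:pair1}. If $|v|\le2$ or $|v_*|\ge|v|/2$, then $\jp v$ and $\jp{v_*}$ are comparable. The other two terms are then bounded separately, by \eqref{eq:pair1}, \eqref{eq:crude} and the inequality $(2-a)_+\le4-a-\kappa$.

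There remains the case $|v|\ge2$, $|v_*|\le|v|/2$, in which $|v-v_*|\ge1$. Choose a rotation $O$ that takes $\omega_0=v/|v|$ to $(v-v_*)/|v-v_*|$, with $\|O-\operatorname{Id}\|\le C|v_*|/|v|$. Put
\[
u(x)=P(m+rOx,\,m-rOx),\qquad u_0(x)=P\Big(\frac{v+|v|x}2,\frac{v-|v|x}2\Big).
\]
Then $\cB^{(n)}P(v,v_*)-\cB^{(n)}P(v,0)=\cB^{(n)}(u-u_0)(\omega_0)$. The two affine maps differ by $O(|v_*|)$, and take values in the ball of radius $|(v,v_*)|$. Hence
\[
\sup|D^2(u-u_0)|\le C\,\frac{|v|^2\,|v_*|\,w}{\min(|v|,\rho)} .
\]
Also $\big||v-v_*|^{-a}-|v|^{-a}\big|\le C|v|^{-a-1}|v_*|$. Together with \eqref{eq:crude}, these bounds give $|KP(v,v_*)-KP(v,0)|\le C|v_*|\tilde\psi_\rho(v)$.
\end{proof}

Split $L_N^{(n)}=L^{\rm far}+L^{\rm near}$ according to whether $|v_i-v_j|\ge1$ or not. Both parts are symmetric Markov generators. For a jump from $V$ to $V'$ write
\[
[G]=G(V')-G(V),\qquad\hat G=\tfrac12\big(G(V)+G(V')\big).
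\]
Let $\mathfrak m$ be the symmetric jump measure of $L^{\rm near}$, so that $\int\Xi\,L^{\rm near}G\ds=-\frac12\int[\Xi][G]\,d\mathfrak m$. With $G=G_t=1+F_t$, define
\[
W_\rho(t)=\int X_\rho F_t\ds,\qquad Y_\rho(t)=\int\tilde X_\rho G\ds,\qquad Q_\rho(t)=\frac1N\int\hat X_\rho\frac{[G]^2}{\hat G}\,d\mathfrak m .
\]
Suppose that $|[\Xi]|\le|[P(v_i,v_j)]|/N$ in every collision of a pair $(i,j)$, with $P$ of class $(\rho,L)$. Then
\begin{equation}\label{eq:near}
\int\big|[\Xi][G]\big|\,d\mathfrak m\le CL\,(Q_\rho Y_\rho)^{1/2}.
\end{equation}
This follows from the Cauchy--Schwarz inequality. Indeed, by the symmetry of $\mathfrak m$, the bound $\hat X_\rho\ge X_\rho/2$, \eqref{eq:pair3} and $a<4$,
\[
N\int\frac{\hat G\,[\Xi]^2}{\hat X_\rho}\,d\mathfrak m\le CL^2\int\frac G{X_\rho}\,\frac1{N^2}\sum_{i<j}\psi_\rho(v_i)\tilde\psi_\rho(v_j)\ds\le CL^2Y_\rho .
\]

From now on we use the notation
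\begin{equation}\label{eq:scales}
T\ge1,\qquad\rho=T^{1/a},\qquad R=T^{1/12},\qquad\Theta=\Theta_q(T).
\end{equation}
By the choice of $k$, each of $R^{a-k}$, $R^{-k/2}$ and $T\rho^{1-k}$ is at most $T^{-q-1}\le\Theta/T$.

\begin{proposition}\label{prop:tails}
The following bounds hold.
\begin{enumerate}[(i)]
\item $W_r(t)\le C\Theta$ for $r\ge R$ and $T/4\le t\le T$.
\item $W_\rho(t)\le C\Theta$ for $0\le t\le T$. Moreover $\int_0^TQ_\rho\,dt\le C\Theta$ and $\int_0^TY_\rho\,dt\le CT^{-c}\Theta$.
\item If $\eta\rho\ge R$, then $\frac1T\int_{T/2}^T\int_{|v|\le\eta\rho}\psi_R\,d\Pi_1F_t\,dt\le C(\eta^a+T^{-c})\Theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Psi(x)=x+N^{-1}x\log x$. As $1\le G\le1+e^{AN}$, we have $G\le\Psi(G)\le CG$ and $1\le\Psi'(G)\le C$. Let $r=r(t)\ge1$ satisfy $-c_0\le(r^a)'\le0$, where $c_0$ will be chosen small, and put
\[
Z(t)=\int X_{r(t)}\,\Psi(G_t)\ds .
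\]
The moments of $\Pi_1\sigma^N$ are bounded uniformly in $N$, so $\int X_r\ds\le Cr^{-k}$. Since $W_r\ge r^{-k}$, the quantity $Z$ is comparable to $W_r$.

By convexity, the far collisions contribute to $Z'$ at most $\int\Psi(G)\,L^{\rm far}X_r\ds$. Let $P=\psi_r(v)+\psi_r(v_*)$ and $x=|v|/r$. Then
\begin{align*}
KP(v,0)&=|v|^{2-a}\int\Big(\cos^2\tfrac\theta2\,\chi(x\cos\tfrac\theta2)+\sin^2\tfrac\theta2\,\chi(x\sin\tfrac\theta2)-\chi(x)\Big)b_n\,d\omega'\\
&\le-c\,|v|^{2-a}\chi(x)\mathbf 1_{x\le1}.
\end{align*}
Here we used \eqref{eq:bn}, the monotonicity of $\chi$, and $\chi(x/4)\le\frac12\chi(x)$ for $x\le1$. Summing \eqref{eq:pair2} over the pairs, and using $\sum\jp{v_j}^2=4N$, we get
\[
L^{\rm far}X_r\le\frac1{2N}\sum_iKP(v_i,0)+C\tilde X_r .
\]
The near collisions contribute
\[
-\frac1{2N}\int\hat X_r\,[G][\log G]\,d\mathfrak m-\frac12\int\widehat{\Psi'(G)}\,[G][X_r]\,d\mathfrak m\le-\frac14Q_r+CY_r,
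\]
by \eqref{eq:near} and the inequality $[G][\log G]\ge[G]^2/\hat G$.

Finally, $\partial_t\psi_r\le Cc_0\big(|v|^{2-a}\chi(x)\mathbf 1_{x\le1}+r^{-k}\big)$. For $c_0$ small we conclude that
\[
\partial_t\psi_r+\tfrac12KP(v,0)+C\tilde\psi_r\le-c\jp v^{-a}\psi_r\mathbf 1_{|v|\le r}+C'r^{-a-\kappa}\psi_r+C'r^{-k}.
\]
Indeed, for $|v|\le r$ we have $\tilde\psi_r\le|v|^{-\kappa}\jp v^{-a}\psi_r$. This is absorbed by the negative term unless $|v|$ is below a constant, in which case $\psi_r\le Cr^{-k}$. For $|v|>r$ we have $\tilde\psi_r\le r^{-a-\kappa}\psi_r$. We have proved
\begin{equation}\label{eq:lyap}
Z'+cQ_r+c\int_{|v|\le r}\jp v^{-a}\psi_r\,d\Pi_1G\le Cr^{-a-\kappa}Z+Cr^{-k}.
\end{equation}

(i) Use \eqref{eq:lyap} on $[0,t]$ with $r(u)^a=r^a+c_0(t-u)$. Then $\int_0^tr(u)^{-a-\kappa}\,du\le C$ and $\int_0^tr(u)^{-k}\,du\le CR^{a-k}$. Also $Z(0)\le C\Theta$, because $r(0)^a\ge c_0T/4$ and $k\ge aq$. Gr\"onwall's lemma gives the claim.

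(ii) Use \eqref{eq:lyap} on $[0,T]$ with $r\equiv\rho$. This gives the bounds on $W_\rho$ and $Q_\rho$. Since $\jp v^{-a}\le1/T$ for $|v|>\rho$, it also gives
\[
\int_0^T\!\!\int\jp v^{-a}\psi_\rho\,d\Pi_1G\,dt\le C\Theta .
\]
Comparing $\jp v$ with $\rho^{1/(k+2)}$ shows that $\tilde\psi_\rho\le\rho^{-\kappa/(k+2)}\jp v^{-a}\psi_\rho+C\rho^{1-k}$. The bound on $Y_\rho$ follows.

(iii) Use \eqref{eq:lyap} on $[T/2,T]$ with a constant $r\ge R$. By (i),
\[
\frac1T\int_{T/2}^T\int_{|v|\le r}\psi_r\,d\Pi_1F_t\,dt\le C\Big(\frac{r^a}T+r^{-\kappa}\Big)\Theta+Cr^{a-k}.
\]
Sum over $r=2^jR\le2\eta\rho$, and note that $\psi_R\mathbf 1_{|v|\le\eta\rho}\le C\sum_r\psi_r\mathbf 1_{|v|\le r}$.
\end{proof}

Below, $o(1)$ denotes a quantity that tends to $0$ as $T\to\infty$, uniformly in $N$, in the admissible $F_0$ and in $t\in[0,T]$, when the parameters $\delta,\eta,\varepsilon$ are fixed.

\begin{proposition}\label{prop:frag}
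For the solution of \eqref{eq:master} and $0\le t\le T$,
\[
\int\E h(\cY_0)\,F_t\ds=\int\E h(\cY_t)\,F_0\ds+o(1)\,\Theta .
\]
\end{proposition}

\begin{proof}
We first replace $h(e)$ by $1-e^{-le}$. Let
\[
\Xi_s=1-\E e^{-l\cY_s}=1-\prod_i\big(1-\varphi_s(v_i)/N\big).
\]
Denote by $\pi_i$ and $\pi_{ij}$ this product with the factor $i$, or the factors $i$ and $j$, omitted. Both lie in $[0,1]$. We have
\[
L^{\rm far}\Xi_s=\frac1{N^2}\sum_{i<j}\pi_{ij}\,KP_s(v_i,v_j)\mathbf 1_{|v_i-v_j|\ge1},\qquad
\partial_s\Xi_s=\frac1N\sum_i\pi_i\,\partial_s\varphi_s(v_i).
\]
Since $0\le\pi_{ij}-\pi_i\le\varphi_s(v_j)/N$ and $\sum_j\varphi_s(v_j)\le C_{\delta,l}N$,
\[
\Big|\frac1N\sum_{j\ne i}\pi_{ij}-\pi_i\Big|\le\frac{C_{\delta,l}}N\le C_{\delta,l}\jp{v_i}^{-\kappa}.
\]
Hence \eqref{eq:pair1}, \eqref{eq:pair2} and \eqref{eq:backward} give
\[
|L^{\rm far}\Xi_s-\partial_s\Xi_s|\le C_{\delta,l}\tilde X_\rho+\epsilon_n .
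\]
The term $\epsilon_n$ accounts for $|v|^{-a}(\cB^{(n)}-\cB)P_s(v,0)$. By \eqref{eq:phibounds} it tends to $0$ as $n\to\infty$, uniformly in $V$ and $s$, for fixed $N$ and $T$. Moreover \eqref{eq:near} applies to $\Xi_s$, and $L^{\rm near}F_u=L^{\rm near}G_u$. Therefore
\[
\Big|\frac d{du}\int\Xi_{t-u}F_u\ds\Big|\le C_{\delta,l}\big(Y_\rho+(Q_\rho Y_\rho)^{1/2}\big)+\epsilon_n .
\]
Integrate over $[0,t]$, use Proposition \ref{prop:tails}(ii), and let $n\to\infty$. This proves the claim for $1-e^{-le}$, with error $C_{\delta,l}T^{-c}\Theta$.

By the Weierstrass theorem, $h'$ is a uniform limit on $[0,4]$ of linear combinations of the functions $e^{-le}$, $l=1,2,\dots$. So for each $\beta>0$ there is a finite sum with
\[
\Big|h(e)-\sum_lc_l(1-e^{-le})\Big|\le\beta e .
\]
By \eqref{eq:S} and \eqref{eq:Y} we have $\E\cY_s\le C_\delta X_\rho$. The replacement therefore costs at most $C_\delta\beta\Theta$, by Proposition \ref{prop:tails}(ii). As $\beta$ is arbitrary, the proof is complete.
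\end{proof}

\section{Entropic Relaxation and Entropic Chaoticity.}\label{sec:relax}

We return to the solution of \eqref{eq:master}, and keep the notation \eqref{eq:scales}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $y(t)=H_N(F_t)/N$. This function is nonincreasing and at most $A$. For bounded $t$ the last assertion of the theorem follows from $\Theta_q(t)\ge t^{-q}$. It is thus enough to consider a large time $T$.

\emph{Step 1: reductions.} Suppose that $N<T^{1/4}$. By \eqref{eq:gap}, $y(T)\le\exp(AT^{1/4}-cT^{1/2})$. Also $-\log\vartheta_T\le C\cE_T\log N$ and $\E\cE_T\le3S(T^{1/2}/9)$. Both $y(T)$ and $\cH_N(T)$ are then $o(1)\Theta$. From now on we assume $N\ge T^{1/4}$.

Let $\tilde\cH(t)=\int\E h(\cE_t)F_0\ds$. By \eqref{eq:quarter}, a spread configuration has at least $N/4$ particles with $\lambda<|v_i|\le4$. For large $T$ each of them satisfies $M_i(T|v_i|^{-a})\le\frac12$ with probability at least $\frac12$, independently of the others. By Hoeffding's inequality, $\cE_T\le3-\lambda^2/32$ except with probability $e^{-cN}$. Together with Lemma \ref{lem:spread}, this gives
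\begin{equation}\label{eq:trunc}
|\cH_N(T)-\tilde\cH(T)|\le Ce^{-cN}\log N=o(1)\Theta .
\end{equation}
The function $h$ is Lipschitz, and $\cE_t$ is nonincreasing in $t$. Hence $\tilde\cH(T)\le C\Theta$ and, for $0<\varepsilon<\frac12$,
\begin{equation}\label{eq:modulus}
|\tilde\cH(t)-\tilde\cH(T)|\le C\varpi(\varepsilon)\Theta\qquad\text{if }|t-T|\le\varepsilon T,
\end{equation}
where
\[
\varpi(\varepsilon)=\sup_{u>0}\ \max(1,u)^q\big(S((1-\varepsilon)u)-S((1+\varepsilon)u)\big).
\]
By \eqref{eq:S}, $\varpi(\varepsilon)\to0$ as $\varepsilon\to0$.

\emph{Step 2: the order of magnitude.} We have $R^{2+a}\le T^{1/2}$. Propositions \ref{prop:defect} and \ref{prop:tails}(i) give
\[
y(t)\le C_1\big(T^{1/2}\cD(F_t)+\Theta\big),\qquad T/4\le t\le T .
\]
By \eqref{eq:Htheorem}, for $s\le t$ in this interval,
\[
y(s)-y(t)\ge c\,(t-s)\,T^{-1/2}\big(y(t)-C_1\Theta\big).
\]
So $(y-C_1\Theta)_+$ is at least halved over every interval of length $CT^{1/2}$. Therefore $y(T/2)\le C_1\Theta+Ce^{-c\sqrt T}\le C\Theta$. This proves the last assertion of the theorem. By \eqref{eq:Htheorem} it also gives
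\begin{equation}\label{eq:Dsmall}
\int_{T/2}^T\cD(F_t)\,dt\le C\Theta .
\end{equation}

\emph{Step 3: the upper bound.} Let $\operatorname{av}$ denote the average over $(1-\varepsilon)T\le t\le T$. By Proposition \ref{prop:defect}, Proposition \ref{prop:tails}(i) and \eqref{eq:Dsmall},
\[
y(T)\le\operatorname{av}y(t)\le\operatorname{av}\int h(X_R)F_t\ds+(C\varepsilon+o(1))\Theta .
\]
Since $\cY_0\ge\cE_{2\delta T}$,
\[
\E(X_R-\cY_0)_+\le R^{-k}+\frac1N\sum_i\psi_R(v_i)\big(1-S(2\delta T|v_i|^{-a})\big).
\]
Fix $\eta>0$. We use Proposition \ref{prop:tails}(iii) for the speeds below $\eta\rho$, and Proposition \ref{prop:tails}(i) for the others. This yields
\[
\operatorname{av}\int\E(X_R-\cY_0)_+F_t\ds\le C\Big(\frac{\eta^a}\varepsilon+1-S(2\delta\eta^{-a})+o(1)\Big)\Theta .
\]
Proposition \ref{prop:frag}, the inequality $\cY_t\le\cE_t$ and \eqref{eq:modulus} now give
\[
y(T)\le\tilde\cH(T)+C\Big(\varepsilon+\varpi(\varepsilon)+\frac{\eta^a}\varepsilon+1-S(2\delta\eta^{-a})+o(1)\Big)\Theta .
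\]
The bracket is as small as we wish if we choose $\varepsilon$, $\eta$ and $\delta$ small, in this order, and then take $T$ large.

\emph{Step 4: the lower bound.} Since $\cY_0\le\cE_{\delta T}$,
\[
\E(\cY_0-e_R)_+\le3S(\delta TR^{-a})=o(1)\Theta .
\]
Apply \eqref{eq:lower} with $p=12(q+1)$, and then Proposition \ref{prop:frag}. We get
\[
y(T)\ge(1-\varepsilon)\int\E h(\cY_0)F_T\ds-o(1)\Theta\ge(1-\varepsilon)\,\tilde\cH\big((1+2\delta)T\big)-o(1)\Theta .
\]
By \eqref{eq:modulus}, this is at least $\tilde\cH(T)-C(\varepsilon+\varpi(2\delta)+o(1))\Theta$. With Step 3 and \eqref{eq:trunc}, we obtain \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
If the energy is uniformly integrable, then $\Theta_1(t)\to0$ uniformly in $N$. If the moments of order $2+p$ are bounded, then $\Theta_{p/a}(t)=O(t^{-p/a})$ uniformly in $N$. The two upper bounds thus follow from Theorem \ref{thm:main}.

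Conversely, choose $u>0$ with $S(u)\ge\frac12$. For $N\ge3$ we have $-\frac32\log\vartheta_t\ge\frac12\cE_t$. So \eqref{eq:main} gives, for $t\ge t_0$,
\[
\frac14\int_{|v|^a\ge t/u}|v|^2\,d\Pi_1F_0^N\le\cH_N(t)\le\frac{H_N(F_t^N)}N+4\varepsilon .
\]
Hence \eqref{eq:uniform} implies uniform integrability.
\end{proof}

To remove the pointwise bound we use the following lemma, which is proved in the Appendix.

\begin{lemma}\label{lem:equipartition}
Let $\{F^N\}$ be entropically $f$-chaotic, and let $A'=H(f|\gamma)+1$. Then $\int|v|^2f=3$, and
\[
\lim_{N\to\infty}\frac1N\int_{F^N>e^{A'N}}F^N\log F^N\ds=0 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:chaotic}]
Write $F_0^N=(1-p_N)G_0^N+p_NB_0^N$, where $G_0^N$ and $B_0^N$ are the normalised restrictions of $F_0^N$ to the set $\{F_0^N\le e^{A'N}\}$ and to its complement. By Lemma \ref{lem:equipartition}, $p_N\to0$ and $p_NH_N(B_0^N)/N\to0$. The master equation is linear and decreases the entropy. The usual bounds on the entropy of a mixture therefore give, for all $t$,
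\[
(1-p_N)H_N(G_t^N)-\log2\le H_N(F_t^N)\le H_N(G_t^N)+p_NH_N(B_0^N).
\]
For large $N$ the density $G_0^N$ is admissible with $A=A'+1$. Thus
\[
\lim_{N\to\infty}\ \sup_{t\ge0}\frac{|H_N(F_t^N)-H_N(G_t^N)|}N=0 .
\]
The family $\{G_0^N\}$ is $f$-chaotic. Its energy is uniformly integrable, because $\int|v|^2f=3$. So Theorem \ref{thm:criterion} applies to it. For each fixed $N$ we also have $H_N(F_t^N)\to0$ as $t\to\infty$, by \eqref{eq:gap} and the same decomposition at an arbitrarily high level. These facts prove \eqref{eq:uniform}.

For the second claim fix $q>p/a$ and a large $t$. Under $G_0^N$, the variable $\cE_t$ converges in probability, as $N\to\infty$, to
\[
\Lambda(t)=\int|v|^2S(t|v|^{-a})f\,dv=\E\int_{|v|^a>t/\zeta}|v|^2f\,dv .
\]
Indeed, its conditional mean given $V$ converges, by chaoticity and uniform integrability. The particles of speed at most $L$ contribute a conditional variance of at most $L^4/N$, and the contribution of the others is at most $e_L$. By \eqref{eq:trunc}, $\cH_N(t)\to h(\Lambda(t))$. Similarly,
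\[
\Theta_q(t)\longrightarrow\int\jp v^2\min(1,\jp v^a/t)^qf\,dv=O(t^{-p/a}).
\]
Dominated convergence gives $t^{p/a}\Lambda(t)\to K\,\E\zeta^{p/a}$, and $h(e)\sim e/2$ as $e\to0$. The claim now follows from \eqref{eq:main}. In the Coulomb case $\mathbb P(\zeta>u)=(1-6u)_+^{2/3}$, so $\E\zeta^{p/3}$ is a Beta integral with the stated value.
\end{proof}

\begin{remark}
Theorem \ref{thm:chaotic} applies to every $f$ with mean zero, $\int|v|^2f=3$ and $H(f|\gamma)<\infty$. To construct a family, condition $f^{\otimes N}$ on the event
\[
|V|^2\le(3+\delta_N)N,\qquad\log f^{\otimes N}(V)\le N\Big(\int f\log f+\delta_N\Big),
\]
where $\delta_N\to0$ so slowly that its probability tends to $1$. Then centre the configuration and rescale it to $\cS_N$, in the spirit of \cite{CT}. The resulting family is $f$-chaotic. By the formula for the volume of a ball, its density is at most $\exp(NH(f|\gamma)+o(N))$. The lower bound \eqref{eq:lowprob} in the Appendix then shows that it is entropically chaotic.
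\end{remark}

\section{Final Remarks.}\label{sec:final}

\begin{itemize}
\item For soft potentials the two features singled out in \cite{CE} have separate roles. Entropic chaoticity alone gives relaxation uniformly in $N$. The moments determine the rate, and the fourth moment is not a threshold: it gives the rate $t^{-2/a}$. By Theorem \ref{thm:chaotic}, the exponent in Theorem \ref{thm:criterion} cannot be improved.
\item The proofs never use equation \eqref{eq:kinetic}. Whenever entropic chaoticity propagates to a solution $f_t$ of that equation, Theorem \ref{thm:chaotic} gives $H(f_t|\gamma)\sim\frac K2\,\E\zeta^{p/a}\,t^{-p/a}$. This is the direction of inference that Kac proposed. We do not prove propagation of chaos here.
\item Kernels with angular cutoff are not covered. The assumption $\nu>0$ is what makes both integrals in \eqref{eq:sints} finite.
\item The error in \eqref{eq:main} is at least $\varepsilon t^{-q}$. For very light tails the theorem therefore gives decay faster than any power, without identifying the rate. We have also not estimated how $t_0$ depends on $\varepsilon$.
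\end{itemize}

\appendix
\section{Additional Proofs.}

Let $Z=(Z_1,\dots,Z_N)$ have law $\gamma^{\otimes N}$. Let $\bar Z$ be its empirical mean, and let $Z^\circ=(Z_i-\bar Z)_i$. Then $V=\sqrt{3N}\,Z^\circ/|Z^\circ|$ has law $\sigma^N$, and is independent of $(\bar Z,|Z^\circ|)$.

\begin{proof}[Proof of Lemma \ref{lem:spread}]
The event $|Z^\circ|^2\le6N$ has probability at least $\frac12$. The measure in question is therefore at most twice the probability that $Z$ is not $3\lambda$-spread.

Suppose that more than $N/2$ of the $Z_i$ lie within $3\lambda$ of a line. Among them choose two, $Z_i$ and $Z_j$, whose projections on the line are extreme. The others then lie within $6\lambda$ of the segment $[Z_i,Z_j]$. A tube of radius $6\lambda$ around a line has Gaussian measure at most $18\lambda^2$. A union bound gives the estimate $2N^22^N(18\lambda^2)^{N/2-2}$. For $N\ge8$ we have $N/2-2\ge N/4$, so it suffices to take $\lambda$ small.
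\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:equipartition}]
Put $e_f=\int|v|^2f\le3$ and $I=H(f|\gamma)+(3-e_f)/4$. We claim that every $f$-chaotic family satisfies
\begin{equation}\label{eq:lowprob}
\lim_{N\to\infty}\int_{\log F^N\le N(I-5\delta)}F^N\ds=0\qquad\text{for all }\delta>0 .
\end{equation}
By the variational formula for the relative entropy, there is a bounded Lipschitz function $\phi$ with
\[
\int e^{\phi+|v|^2/4}\,d\gamma=1,\qquad\int\phi f\ge H(f|\gamma)-\frac{e_f}4-\delta .
\]
Let $U=\{V:\frac1N\sum\phi(v_i)\ge\int\phi f-\delta\}$. By chaoticity, $\int_UF^N\ds\to1$.

There are events of probability tending to $1$, determined by $(\bar Z,|Z^\circ|)$, on which $|Z-V|^2=o(N)$ and $|Z|^2\ge(3-4\delta)N$. By independence and Markov's inequality, for large $N$,
\[
\sigma^N(U)\le2\,\mathbb P\Big(\sum_i\phi(Z_i)+\frac{|Z|^2}4\ge N(I-4\delta)\Big)\le2e^{-N(I-4\delta)} .
\]
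The integral in \eqref{eq:lowprob} is thus at most $\int_{U^c}F^N\ds+2e^{-\delta N}$. This proves the claim.

Now assume entropic chaoticity, and consider the nonnegative variables $N^{-1}\log_+F^N$ under $F^N\sigma^N$. Their means tend to $H(f|\gamma)\le I$. By \eqref{eq:lowprob}, $(I-N^{-1}\log_+F^N)_+$ tends to $0$ in mean. Hence $I=H(f|\gamma)$, that is $e_f=3$, and the variables converge in mean to $H(f|\gamma)$. Since $A'>H(f|\gamma)$, the lemma follows.
\end{proof}

\end{document}
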